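\documentclass[10pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\newcommand{\ve}{\varepsilon}
\newcommand{\les}{\lessapprox}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{Nonexistence of chaotic breathers in the soliton region of generalized KdV equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the solutions of a generalized KdV equation that travel to the right without dispersing, as solitons and Gardner breathers of positive velocity do. For every smooth nonlinearity, and with no restriction on size, we prove that a compact family of such solutions has $(i)$ finite dimension and $(ii)$ zero topological entropy. Consequently an isolated wave, however large, converges to a finite dimensional set on which the dynamics is not chaotic. The proof uses neither integrability nor closeness to a known solution. It rests on the fact that the tail behind a non-radiating wave is a linear record of the future of the wave.
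\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Preliminaries}
This paper concerns localized solutions, of arbitrary size, of the generalized Korteweg--de Vries equation
\begin{equation}\label{gKdV}
u_t+(u_{xx}+f(u))_x=0,\qquad u(t,x)\in\R,\quad (t,x)\in\R^2 .
\end{equation}
Our only assumption on the nonlinearity is
\begin{equation}\label{hypf}
f\in C^\infty(\R),\qquad f(0)=f'(0)=0 .
\end{equation}
The choice $f(u)=3\mu u^2+u^3$ gives the Gardner equation, which is completely integrable, like its relatives KdV and mKdV. The cases of interest here are the non-integrable ones, such as $f(u)=u^4$ or the Gardner nonlinearity with higher order corrections.

By a \emph{solution} on an interval $I$ we mean a distributional solution in $L^\infty(I;H^1(\R))$. It is uniformly continuous in $(t,x)$, and continuous in time with values in $L^2$. If $f$ is a polynomial of degree at most four, every $H^1$ datum produces such a solution with $I=\R$, by the local theory of Kenig, Ponce and Vega \cite{KPV1} and the conservation of mass and energy. Equation \eqref{gKdV} is invariant under translations and under the reflection
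\begin{equation}\label{refl}
u(t,x)\mapsto u(-t,-x).
\end{equation}
We write $\|\cdot\|$ for the norm of $L^2(\R)$.

\subsection{Breathers and other coherent structures}
Linear waves move to the left, and solitons $Q_c(x-ct)$ move to the right. The Gardner equation also has breathers, some of which move to the right. They are localized, periodic in time up to translation, and stable in $H^2$, as proved by Alejo \cite{A} following the work of Alejo and Mu\~noz on mKdV \cite{AM}. A description of the long time behavior of \eqref{gKdV} must therefore allow for objects other than solitons. The natural class is that of the $L^2$-compact solutions of Martel and Merle \cite{MM1}.

\begin{defn}[Coherent family]\label{defcoh}
A nonempty set $\cN$ of solutions defined for all $t\in\R$ is a coherent family if there are $\beta,K>0$, and for each $u\in\cN$ a Lipschitz function $y_u$, such that
\[
\beta\le y_u'\le K,\qquad K^{-1}\le\|u(t)\|\le\|u(t)\|_{H^1}\le K,
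\qquad
\lim_{r\to\infty}\ \sup_{u\in\cN,\,t\in\R}\int_{|x-y_u(t)|>r}u^2(t,x)\,dx=0 .
\]
\end{defn}

These conditions survive if we add to $\cN$ all space-time translates of its members, and then all locally uniform limits of sequences with $y_u(0)$ bounded. We always assume that this has been done. Members of $\cN$ decay exponentially (Lemma \ref{decay}), so the center of mass $X(\phi)=\|\phi\|^{-2}\int x\phi^2$ is defined. The \emph{hull} of $\cN$, and the flow on it, are
\[
\cK:=\{u(0):\ u\in\cN,\ X(u(0))=0\},\qquad S_t(u(0)):=u\big(t,\cdot+X(u(t))\big).
\]
A soliton is a fixed point of $S_t$, and a breather is a periodic orbit. The central difficulty in the soliton resolution problem is to find out what else can occur.

Martel and Merle proved, for power nonlinearities and for a large class of others, Liouville theorems which state that a compact solution close to a soliton is a soliton \cite{MM1,MM2}. Friederich \cite{F} treated solutions close to a sum of solitons. For $f(u)=u^5$, Zhang, Liu and Li \cite{ZLL} recently classified all solutions whose mass is at most that of the soliton. Mu\~noz and Ponce \cite{MP} excluded standing breathers for several classes of nonlinearities. In the integrable cases one can use inverse scattering; see for instance Chen and Liu \cite{CL}.

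Much less is known for large solutions of non-integrable equations. Laurent and Martel \cite{LM} proved that $L^2$-compact solutions are smooth and decay exponentially. We know of no general result on their dynamics. Computations show long-lived oscillating waves in non-integrable models \cite{HRSY}, and nothing so far prevented a localized wave from oscillating chaotically forever. The same gap appears for the Schr\"odinger equation in high dimensions, where Tao \cite{T} constructed a compact attractor whose dynamics is not described.

\subsection{Main results}
We show that chaotic waves of this kind do not exist.

\begin{thm}\label{main}
Let $f$ satisfy \eqref{hypf}. The hull of any coherent family has finite dimension, and the flow on it has zero topological entropy.
\end{thm}

Theorem \ref{main2} gives the detailed statement. In particular, $\cK$ contains no horseshoe. Moreover, under any invariant measure, a finite-valued measurement of the profile, repeated at unit time intervals, is almost surely determined by its own past.

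The theorem applies to the long time behavior of any wave that stays isolated. The wave may be arbitrarily large. The radiation around it need only be small in amplitude, not in mass or energy.

\begin{thm}\label{attr}
Let $f$ satisfy \eqref{hypf}, let $\beta>0$, and choose $\ve_0>0$ such that $|f'|\le\beta/4$ on $[-\ve_0,\ve_0]$. Let $u$ be a solution on $[0,\infty)$. Suppose that there are $R>0$ and a Lipschitz function $y$ with $y'\ge\beta$ such that
\begin{equation}\label{isol}
|u(t,x)|\le\ve_0\quad\text{whenever}\quad |x-y(t)|\ge R .
\end{equation}
Then either $\|u(t)\|_{L^2(x>3\beta t/4)}\to0$, or there is a coherent family with hull $\cK$ such that
\[
\lim_{t\to\infty}\ \inf_{\phi\in\cK,\ h\in\R}\|u(t)-\phi(\cdot-h)\|_{L^2(x>3\beta t/4)}=0 .
\]
The set $\cK$ is finite dimensional and has zero topological entropy.
\end{thm}

\begin{rem}
These results fall short of a classification. We do not prove that coherent solutions are quasi-periodic, and we do not decide whether an equation such as the quartic one has breathers. Structures that stand still or move to the left are not covered. On the other hand, Gardner breathers show that under \eqref{hypf} alone the flow on $\cK$ need not be trivial.
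\end{rem}

The mechanism is the following. Behind a wave of speed $c$, the solution is typically close to a multiple of $e^{\la x-\la^3t}$, with $\la^2=c$. Modulations of this exponential travel at speed $3\la^2=3c$, so they move \emph{toward} the wave. If nothing is radiated, the future oscillations of the wave are thus already present in its tail, and can be read off by linear functionals. We turn this observation into a count of orbits in three steps.

First, solutions that were close to each other for a long time in the past are, at the present time and with exponential accuracy, values of one polynomial map. The number $d$ of its variables is fixed.

Second, the absence of radiation carries this polynomial description into the future, in the tail. It remains valid long after chaotic orbits would have separated. This is the main point, and it comes from an analytic continuation between two branches of the dispersion relation (Lemma \ref{taillem}).

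Third, the tail determines the solution. Since polynomials in $d$ variables have few sign patterns, there are few possible futures.

Several tools are borrowed. Monotonicity of the mass goes back to Kato \cite{Kato} and Martel--Merle \cite{MM1}, and the exponentially weighted spaces are those of Pego and Weinstein \cite{PW}. Finite dimension follows from a squeezing argument that is classical for dissipative systems \cite{La}. Polynomial approximation was brought to entropy estimates by Yomdin \cite{Y}. Our unique continuation estimate is a long time variant of those in \cite{KPV2,EKPV}. Tails were used by Martel and Merle \cite{MM3}, in a different way, to prove that collisions are inelastic. The conclusion is reminiscent of Remling's oracle theorem \cite{R} for reflectionless Jacobi matrices, although no Lax operator is available here.

\subsection{Organization of this paper}
Section \ref{S2} contains the decay estimates and the proof of finite dimension. In Section \ref{S3} we study the linearized flow and obtain the polynomial parametrization. Section \ref{S4} extends it to the tail at later times, and Section \ref{S5} counts the possible futures. The two theorems are proved in Section \ref{S6}. The appendix contains the unique continuation estimate.

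\section{Localization and dimension of coherent families}\label{S2}

\subsection{Monotonicity and decay}
Put $b_0=\sqrt\beta/2$ and $\psi(x)=(1+e^{-b_0x})^{-1}$. Then $0<\psi'\le b_0e^{-b_0|x|}$ and $|\psi'''|\le b_0^2\psi'$. The next two lemmas are essentially known \cite{MM1,LM}. We give their short proofs because we need uniform constants.

\begin{lem}\label{mono}
Let $u$ be a solution with $\|u(t)\|_{H^1}\le K$ which satisfies \eqref{isol}, with $y'\ge\beta$. Let $\ell(t)=x_0+\beta t/2$, and suppose that $|y-\ell|\ge r$ on $[t_1,t_2]$. Then, with $C=C(f,\beta,K,R)$,
\[
\int\psi(x-\ell(t_2))u^2(t_2)\le\int\psi(x-\ell(t_1))u^2(t_1)+Ce^{-b_0r}.
\]
\end{lem}

\begin{proof}
Kato's identity, which is justified by mollification, reads
\[
\frac{d}{dt}\int\psi(x-\ell)u^2=\int -3\psi'u_x^2+\Big(\psi'''-\frac\beta2\psi'\Big)u^2+2\psi'\int_0^usf'(s)\,ds .
\]
The integrand is nonpositive where $|u|\le\ve_0$. Hence the right side is at most $Ce^{-b_0|y-\ell|}$. We integrate this bound, using $(y-\ell)'\ge\beta/2$.
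\end{proof}

For $\sigma>0$, the operator $e^{\sigma x}e^{-t\partial_x^3}e^{-\sigma x}$ is a Fourier multiplier of modulus $e^{\sigma^3t-3\sigma t\xi^2}$. Therefore, for $t>0$ and $j\ge0$,
\begin{equation}\label{smoothing}
\|e^{\sigma x}e^{-t\partial_x^3}g\|_{H^{s+j}}\le C(1+t^{-j/2})e^{\sigma^3t}\|e^{\sigma x}g\|_{H^s}.
\end{equation}

From now on a coherent family $\cN$ is fixed. All constants may depend on $f$ and $\cN$.

\begin{lem}\label{decay}
Let $\ga=b_0/4$. For all $j\ge0$ and $u\in\cN$,
\begin{equation}\label{dec}
|\partial_x^ju(t,x)|\le C_je^{-\ga|x-y_u(t)|}.
\end{equation}
\end{lem}

\begin{proof}
By Definition \ref{defcoh}, \eqref{isol} holds with the same $R$ for all $u\in\cN$. Apply Lemma \ref{mono} with $\ell(t_2)=y_u(t_2)+r$, and let $t_1\to-\infty$. The integral at time $t_1$ tends to zero. So the mass in $x>y_u+r$ is $O(e^{-b_0r})$, and by \eqref{refl} so is the mass in $x<y_u-r$. Thus $\cosh(\ga(x-y_u))u$ is uniformly bounded in $L^2$.

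Suppose that it is uniformly bounded in $H^s$. So is $\cosh(\ga(x-y_u))f(u)$, because $f(u)/u$ is bounded in $H^{\max(s,1)}$. Duhamel's formula on $[t-1,t]$ and \eqref{smoothing} with $j\le3/2$ then bound $e^{\ga(x-y_u)}u$ in $H^{s+1/2}$. By \eqref{refl}, the same is true for the weight $e^{-\ga(x-y_u)}$. The lemma follows by induction.
\end{proof}

It follows that $X(u(t))$ is Lipschitz, that $|X(u(t))-y_u(t)|\le C$, and that $\cK$ is compact in every $H^s$. The difference $z=u-v$ of two members of $\cN$ solves
\begin{equation}\label{diff}
z_t+z_{xxx}+(Vz)_x=0,\qquad V=\int_0^1f'(v+sz)\,ds,\qquad |V|\le C(|u|+|v|).
\end{equation}
Since $V_x$ is bounded,
\begin{equation}\label{lip}
\|u(t)-v(t)\|\le e^{C|t|}\|u(0)-v(0)\| .
\end{equation}
Hence $S_t$ is a well defined continuous flow on the compact metric space $(\cK,\|\cdot\|)$.

\subsection{Finite dimension}
Let $a=\ga/2$, so that $a^2<\beta/2$. Let $Y$ be the Hilbert space with norm $\|z\|_Y=\|e^{ax}z\|$. Note that
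\begin{equation}\label{interp}
\|z(\cdot+h)\|_Y=e^{-ah}\|z\|_Y,\qquad \|z\|^2\le\|z\|_Y\|e^{-ax}z\| .
\end{equation}
If $V$ is bounded, \eqref{smoothing} with $j=1$ shows that the equation $z_t+z_{xxx}+(Vz)_x=H_x$ is well posed in $Y$ forward in time, with
\begin{equation}\label{wp}
\sup_{0\le t\le m}\|z(t)\|_Y\le C_m\Big(\|z(0)\|_Y+\sup_{0\le t\le m}\|H(t)\|_Y\Big).
\end{equation}

\begin{lem}\label{compact}
Suppose that $H=0$, $\|z(0)\|_Y\le1$, and $|V|\le Me^{-\ga|x|}$ for $0\le t\le m$. Then $z(m)-e^{-m\partial_x^3}z(0)$ lies in a compact subset of $Y$ that depends only on $m$ and $M$.
\end{lem}

\begin{proof}
For $\sigma\in\{a/2,a,2a\}$, the function $e^{\sigma x}Vz$ is bounded in $L^2$, by \eqref{wp}. By \eqref{smoothing} with $j=3/2$, the Duhamel term multiplied by $e^{\sigma x}$ is bounded in $H^{1/2}$. Rellich's theorem concludes the proof.
\end{proof}

\begin{prop}\label{dim}
There is $d_0$ such that, for $0<\rho\le1$, the set $\cK_1=\{u(0):u\in\cN,\ |X(u(0))|\le1\}$ can be covered by $C\rho^{-d_0}$ sets of $L^2$ diameter at most $\rho$.
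\end{prop}

\begin{proof}
Let $n(\rho)$ be the least number of sets of $Y$ diameter at most $\rho$ that cover $\cK_1$. It is finite by \eqref{dec}. For any $m>0$, every element of $\cK_1$ has the form $u(m,\cdot+j)$, where $u(0)\in\cK_1$ and $j$ is an integer in $[\beta m-C,Km+C]$. Fix $m$ so large that $e^{a^3m-aj}\le1/8$ for all these $j$.

Suppose that $u(0),v(0)\in\cK_1$ and $\|u(0)-v(0)\|_Y\le\rho$. By \eqref{diff} and Lemma \ref{compact}, $(u-v)(m,\cdot+j)$ is within $\rho/8$ of $\rho\mathcal B$, where $\mathcal B\subset Y$ is a fixed compact set. Covering $\mathcal B$ by balls of radius $1/8$, we get $n(\rho/2)\le Cn(\rho)$. So $n(\rho)$ grows at most like a power of $1/\rho$. By \eqref{interp} and \eqref{dec}, the same holds in $L^2$.
\end{proof}

\section{Spectral properties around a coherent structure}\label{S3}

\subsection{The linearized flow}
Fix an ergodic $S_1$-invariant probability measure $\nu$ on $\cK$. For $\phi=u(0)\in\cK$, define an operator $A^n(\phi)$ on $Y$ by
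\[
A^n(\phi)z(0)=z\big(n,\cdot+X(u(n))\big),\qquad\text{where}\quad z_t+z_{xxx}+(f'(u)z)_x=0 .
\]
This is a bounded, strongly continuous cocycle over $S_1$. By Lemma \ref{compact} and \eqref{interp}, $A^n(\phi)$ is the sum of a compact operator and an operator of norm at most $Ce^{-a\beta n/2}$. Its top Lyapunov exponent is nonnegative, because $A^n(\phi)\phi_x=(S_n\phi)_x$. The cocycle is therefore quasi-compact.

We apply the multiplicative ergodic theorem for quasi-compact cocycles over an invertible base \cite{GQ}; see also \cite{BD} for the tempered bounds. It says that the exponents above $-a\beta/2$ are isolated and have finite multiplicity. Choose $\kappa\in(0,a\beta/2)$ such that $-\kappa$ is not an exponent. The theorem then gives, for $\nu$-almost every $\phi$, a projection $\pi(\phi)$ of fixed finite rank $d$. These projections commute with the cocycle, which is invertible between their ranges, and for $n\ge0$,
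\begin{equation}\label{dich}
\|A^n(\phi)(I-\pi(\phi))\|_{Y\to Y}\le M(\phi)e^{-\kappa n},\qquad
\|A^{-n}(\phi)\pi(\phi)\|_{Y\to Y}\le M(\phi)e^{\kappa n}.
\end{equation}
Here $M\ge1$ is measurable and $\log M(S_n\phi)=o(|n|)$.

By Birkhoff's theorem there is $c\in[\beta,K]$ such that $X(u(t))=ct+o(|t|)$ for $\nu$-almost every $\phi=u(0)$. By Egorov's theorem there are sets $G\subset\cK$, of measure arbitrarily close to one, such that
\begin{equation}\label{good}
\max_{|n|\le T}\log M(S_n\phi)+\max_{|t|\le T}|X(u(t))-ct|=o(T)\quad\text{uniformly for }\phi\in G .
\end{equation}
Fix such a set. We call $u\in\cN$ \emph{good} if $u(0)$ is a translate of an element of $G$.

\begin{defn}[Cluster]
Let $\eta>0$, let $T$ be a large integer, and put $\delta=e^{-\eta T}$. A cluster is a nonempty set $\cC$ of good solutions such that $\|u(t)-v(t)\|\le\delta$ for all $u,v\in\cC$ and $-T\le t\le0$.
\end{defn}

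We write $A\les B$ if $A\le e^{o(T)}B$ as $T\to\infty$. The function $o(T)$ may depend on $G$, on $\eta$ and on other fixed parameters, but not on the cluster or its members.

\subsection{Polynomial parametrization of a cluster}
Choose $u_*\in\cC$, and translate the cluster so that $u_*(0)\in G$. The masses are bounded below and $\delta$ is small. So on $[-T,0]$ the centers of all members stay within a bounded distance of $X(u_*(t))$. Define the coordinate
\[
\zeta(u):=\pi(u_*(0))\big(u(0)-u_*(0)\big)\in\R^d ,
\]
where the range of the projection has been identified with $\R^d$. Let $\mathcal V_k$ be the space of functions on $\cC$ that are polynomials in $\zeta$ of degree at most $k$. Its dimension $D$ is at most $\binom{k+d}{d}$.

Take a basis $P_1,\dots,P_D$ of $\mathcal V_k$. Choose nodes $u_1,\dots,u_D\in\cC$ for which $|\det(P_i(u_j))|$ is at least half of its supremum. By Cramer's rule, the associated Lagrange functions $L_i\in\mathcal V_k$ satisfy $|L_i|\le2$ on $\cC$. For a family of functions $h=(h_u)_{u\in\cC}$, we set
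\[
(\Pi_kh)_u:=\sum_{i=1}^DL_i(u)\,h_{u_i}.
\]
We shall use three properties of $\Pi_k$.
\begin{enumerate}
\item It commutes with linear operations in $(t,x)$ that do not depend on $u$.
\item For any seminorm, it increases the supremum over $u\in\cC$ by a factor of at most $2D$.
\item $\Pi_kh=h$ if the function $u\mapsto h_u(t,x)$ belongs to $\mathcal V_k$ for each $(t,x)$.
\end{enumerate}
We drop the index $u$, and we write
\[
w_k:=(I-\Pi_k)u
\]
for the interpolation error of the solutions themselves. All estimates are uniform in $u\in\cC$. Since $w_k$ is a finite combination of members of $\cN$, it decays exponentially \emph{on both sides}.

\begin{prop}\label{past}
There is $k_0=k_0(\eta)$ such that $\|w_k(0)\|\les e^{-\kappa T/2}$ for each fixed $k\ge k_0$.
\end{prop}

\begin{proof}
Put $z=u-u_*$ and $Q(z)=f(u_*+z)-f(u_*)-f'(u_*)z$. For $k\ge1$ we have $w_k=(I-\Pi_k)z$, and
\[
\partial_tw_k+\partial_x^3w_k+\partial_x(f'(u_*)w_k)=-\partial_x(I-\Pi_k)Q(z),\qquad
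\pi(u_*(0))w_k(0)=(I-\Pi_k)\zeta=0 .
\]
Let
\[
[h]:=\sup_{u\in\cC}\ \sup_{-T\le t\le0}e^{\kappa t}\big\|h\big(t,\cdot+X(u_*(t))\big)\big\|_Y .
\]
At integer times, the recentered $w_k$ obeys a linear recursion governed by the cocycle, with a source that is controlled by \eqref{wp}. We solve for its $I-\pi$ component forward from $t=-T$. We solve for its $\pi$ component backward from $t=0$, where it vanishes. By \eqref{dich} and \eqref{good}, with \eqref{wp} for the intermediate times,
\begin{equation}\label{LP}
[w_k]\les e^{-\kappa T}+[(I-\Pi_k)Q(z)] .
\end{equation}

Fix an integer $r\ge\max(2,2\kappa/\eta)$, and let $Q_r$ be the Taylor polynomial of $Q$ of degree $r$. On $[-T,0]$ we have $|z|+|\Pi_kz|\le C_k\delta^{1/2}$, by the Gagliardo--Nirenberg inequality. Since $Q_r'(0)=0$,
\[
|Q(z)-Q_r(\Pi_kz)|\le C_{k,r}\big(\delta^{r/2}|z|+\delta^{1/2}|w_k|\big).
\]
By property (3), $I-\Pi_{rk}$ annihilates $Q_r(\Pi_kz)$. So \eqref{LP} gives
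\[
[w_{rk}]\les e^{-\kappa T}+\delta^{1/2}[w_k].
\]
We start from $[w_1]\le C$ and iterate $r$ times. This yields $[w_{k_0}]\les e^{-\kappa T}$ for $k_0=r^r$. The same bound holds for $k\ge k_0$, because $w_k=(I-\Pi_k)w_{k_0}$. The conclusion follows from \eqref{interp}.
\end{proof}

\section{Rigidity of the tail}\label{S4}

In this section and the next we use the frame of speed $c$; that is, we write $x$ for $x-ct$. The linear part of the equation becomes $\partial_t+\partial_x^3-c\partial_x$. By \eqref{dec} and \eqref{good}, the members of a cluster satisfy
\begin{equation}\label{frame}
|u(t,x)|\les e^{-\ga|x|},\qquad 0\le t\le T .
\end{equation}

The following lemma is linear. It concerns a solution that starts almost from zero and does not radiate. Such a solution decays on the left nearly as fast as its source does, however fast that may be.

\begin{lem}\label{taillem}
Let $\theta>0$ and $a<\La<\La'$. There is $\theta'\in(0,\theta]$, which depends only on $\theta,\La,\La',\ga,c$, with the following property. Suppose that $w_t+w_{xxx}-cw_x=H_x$ on $[0,\theta T]$, and that on this interval
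\[
|w|+|H|\les e^{-\ga|x|},\qquad \|w(0)\|\les e^{-\theta T},\qquad
\|e^{-\La'x}H(t)\|_{L^2(x>-\theta T)}\les1 .
\]
Then $\|e^{-\La x}w(t)\|_{L^2(x>-\theta'T)}\les1$ for $0\le t\le\theta'T$.
\end{lem}

\begin{proof}
We call a quantity \emph{negligible} if it is $\les e^{-bT}$, for some $b>0$ that depends only on $\theta,\La,\La',\ga,c$. Put $T_1=\theta T$ and $\La_1=(\La+\La')/2$. For $\la=\sigma+i\xi$, write $\hat g(\la)=\int e^{-\la x}g\,dx$. Then
\[
\hat w_t=p\,\hat w+\la\hat H,\qquad p(\la):=c\la-\la^3,\qquad q:=\re p=\sigma(c-\sigma^2+3\xi^2).
\]
On the line $\sigma=a$ we have $q\ge q_0(1+\xi^2)$ with $q_0>0$. Also $q\ge2\sigma\xi^2$ whenever $0<\sigma\le\La'\le|\xi|$.

Split $H=H_1+H_2$, where $H_1=H\mathbf 1_{x>-\theta T}$. The functions $e^{-ax}H_2$ and $e^{-ax}w(0)$ are negligible in $L^1\cap L^2$; for the second one, cut the integrals at $|x|=\theta T/(2a)$. The transform $\hat H_1$ is holomorphic for $\sigma>0$, and $e^{-\sigma x}H_1$ is $\les1$ in $L^1\cap L^2$ for $a\le\sigma\le\La_1$.

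\medskip
\emph{Step 1. Analytic continuation.} Define
\[
\cR(\la):=\la\int_0^{T_1}e^{-sp}\hat H_1(s,\la)\,ds .
\]
On the line $\sigma=a$, the equation gives
\[
\cR=e^{-T_1p}\hat w(T_1)-\hat w(0)-\la\int_0^{T_1}e^{-sp}\hat H_2\,ds .
\]
Hence $\cR$ is negligible on the segment $J=\{\sigma=a,\ |\xi|\le2\La'\}$. Here we have used the decay of $w(T_1)$ on the left, that is, the absence of radiation.

Consider the connected domain
\[
\Omega=\{a<\sigma<\La_1,\ |\xi|<2\La',\ q>0\}.
\]
On its closure $|\cR|\les1$. Let $\omega$ be the harmonic measure of $J$ in $\Omega$. By the two-constants theorem, $|\cR|\les e^{-bT\omega}$ for some $b>0$.

Let $\Gamma$ be the boundary of the rectangle $\{a\le\sigma\le\La,\ |\xi|\le\La'\}$. The compact set $\Gamma\cap\{q\ge0\}$ meets $\partial\Omega$ only at interior points of $J$ and, possibly, on the smooth hyperbola $\sigma^2=c+3\xi^2$. By Hopf's lemma, $\omega\ge b'q$ on this set, for some $b'>0$. Therefore, if $\theta'\le bb'/2$,
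\begin{equation}\label{Rbound}
|e^{tp}\cR|\les e^{-bb'Tq/2}\quad\text{on }\Gamma\cap\{q\ge0\},\qquad 0\le t\le\theta'T .
\end{equation}

\medskip
\emph{Step 2. Reconstruction of $w$.} Assume also that $\theta'\le\theta/2$, and let $0\le t\le\theta'T$. Define $B$ and $W$ by
\[
\hat B(t)=-\la\int_t^{T_1}e^{(t-s)p}\hat H_1(s)\,ds,\qquad
W(t,x)=\frac1{2\pi i}\int_{\La-i\La'}^{\La+i\La'}e^{\la x+tp}\,\cR\,d\la .
\]
On the line $\sigma=a$,
\[
\hat w(t)-\hat B(t)=e^{(t-T_1)p}\hat w(T_1)-\la\int_t^{T_1}e^{(t-s)p}\hat H_2\,ds .
\]
Since $q\ge q_0(1+\xi^2)$ there, $\|e^{-ax}(w-B)\|$ is negligible.

In the integral that defines $W$, move the contour to the other three sides of $\Gamma$. There $q$ is bounded below by a positive constant. By \eqref{Rbound}, $\|W\|_{L^2(x<0)}$ is negligible.

Finally, the transform of $B+W$ on the line $\sigma=\La$ is $\hat B+\mathbf 1_{|\xi|\le\La'}e^{tp}\cR$. On the part of this line where $q\ge0$, both terms are $\les1$ in $L^2_\xi$. Indeed, $|\la|e^{-(s-t)q}\le C(1+(s-t)^{-1/2})$ there, and \eqref{Rbound} applies. On the part where $q<0$ we have $|\xi|<\La'$, and the two terms add up to
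\[
\la\int_0^te^{(t-s)p}\hat H_1(s)\,ds,
\]
which is again $\les1$. By Plancherel's theorem, $\|e^{-\La x}(B+W)\|\les1$.

Thus, on $x<0$, $w$ differs from $B+W$ by a function that is negligible in $L^2$. On $-\theta'T<x<0$ the weight $e^{-\La x}$ is at most $e^{\La\theta'T}$, so it suffices to decrease $\theta'$. On $x\ge0$ the conclusion follows directly from the hypothesis.
\end{proof}

Iteration of this lemma shows that the future tail is a polynomial in $\zeta$, up to an error that decays at any prescribed exponential rate.

\begin{prop}\label{future}
For each $\La\ge a$ there is $\theta\in(0,\min(1,\kappa/2)]$, independent of $G$ and $\eta$, with the following property. For every $\eta>0$ there is $k\ge k_0(\eta)$ such that
\[
\|e^{-\La x}w_k(t)\|_{L^2(x>-\theta T)}\les1,\qquad 0\le t\le\theta T .
\]
\end{prop}

\begin{proof}
For $\La=a$ this follows from \eqref{frame}. It suffices to pass from $\La$ to $\La+\ga/2$. Fix an integer $r\ge2$ with $r\ga>\La+\ga$, and let $f_r$ be the Taylor polynomial of $f$ of degree $r$ at zero. The function $w=w_{rk}$ solves $w_t+w_{xxx}-cw_x=H_x$, with
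\[
H=-(I-\Pi_{rk})f(u)=-(I-\Pi_{rk})\big(f(u)-f_r(\Pi_ku)\big).
\]
By \eqref{hypf} and \eqref{frame},
\[
|f(u)-f_r(\Pi_ku)|\le C|u|^{r+1}+C\big(|u|+|\Pi_ku|\big)|w_k|\les e^{-r\ga|x|}+e^{-\ga|x|}|w_k| .
\]
Together with \eqref{frame} and Proposition \ref{past}, this verifies the hypotheses of Lemma \ref{taillem} with $\La'=\La+\ga$. The lemma gives the claim at the rate $\La+\ga/2$, with a new $\theta$ that does not depend on $G$ or $\eta$.
\end{proof}

\section{Unique continuation and counting}\label{S5}

To go from the tail to the whole solution we use the following estimate. Its loss is only polynomial in the length of the time interval, even though the potential wanders.

\begin{lem}\label{carl}
Given $K_1>0$, there is $\La_0=\La_0(K_1,\ga,c)\ge\ga$ with the following property. Let $y_1,y_2$ be $K_1$-Lipschitz functions, and suppose that
\[
|V|\le K_1\chi^2,\qquad \chi(t,x):=e^{-\ga|x-y_1(t)|/2}+e^{-\ga|x-y_2(t)|/2}.
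\]
Let $z_t+z_{xxx}-cz_x+(Vz)_x=H$ on $[0,T_1]$, with $e^{-\La_0x}z\in C([0,T_1];H^3)$. Then, for $0\le\tau\le1$ and $0\le t\le T_1$,
\[
e^{-\tau t}\|e^{-\La_0x}z(t)\|\le C(1+T_1)^2\Big(\|e^{-\La_0x}z(0)\|+e^{-\tau T_1}\|e^{-\La_0x}z(T_1)\|+\sup_s\|e^{-\La_0x}H(s)\|\Big).
\]
\end{lem}

\begin{proof}
See Appendix \ref{app}.
\end{proof}

\begin{prop}\label{count}
There are $\theta,\eta_0,C_0>0$, which depend only on $\cN$ and $\nu$, with the following property. Let $G$ be as in \eqref{good}, let $0<\eta<\eta_0$, and let $T$ be sufficiently large. Then every cluster can be divided into at most $e^{C_0\eta T}$ classes, in each of which
\[
\|u(t)-v(t)\|\le\delta\quad\text{for}\quad 0\le t\le\theta T/6 .
\]
\end{prop}

\begin{proof}
By \eqref{dec} and \eqref{diff}, the potential $V$ associated with two members of $\cN$ satisfies the hypothesis of Lemma \ref{carl}, with a fixed $K_1$. Let $\La_0$ be the corresponding constant, and take $\theta$ and $k$ from Proposition \ref{future} with $\La=2\La_0$. Set
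\[
T_1=\theta T,\qquad L=\frac{16\eta T}{\ga},\qquad \rho=e^{-2\La_0L},\qquad \tau=\frac{3\La_0L}{2T_1},
\]
so that $e^{-\tau T_1}=\rho^{3/4}$. Choose $\eta_0$ so small that $2L\le T_1$, $\rho\ge e^{-\kappa T/2}$ and $\tau\le1$.

\medskip
\emph{Step 1. The classes.} For fixed $(t,x)$, the number $\Pi_ku(t,x)$ is a polynomial in $\zeta(u)\in\R^d$ of degree at most $k$. As a function of $(t,x)$, $\Pi_ku$ is bounded and Lipschitz, with constants independent of $T$. Take a grid of mesh $\rho$ in $[0,T_1]\times[-T,T]$, and take the multiples of $\rho$ in the range of these functions as thresholds. We put two solutions in the same class if, at each grid point, their values of $\Pi_ku$ exceed the same thresholds.

By Warren's theorem \cite{War}, $m\ge d$ polynomials of degree at most $k$ on $\R^d$ have at most $(4ekm/d)^d$ patterns of strict signs. Subtracting a small constant from each polynomial gives the same bound for the patterns ``positive or not''. Here $m\les\rho^{-3}$, so the number of classes is $\les\rho^{-3d}$. For large $T$ this is at most $e^{C_0\eta T}$, with $C_0=1+96d\La_0/\ga$. The exponent involves $d$ but not $k$.

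If $u$ and $v$ are in the same class, then
\begin{equation}\label{same}
|\Pi_ku-\Pi_kv|\les\rho\quad\text{on }[0,T_1]\times[-T,T].
\end{equation}

\medskip
\emph{Step 2. Closeness within a class.} Let $z=u-v$ and $J=(-L-1,-L)$. By \eqref{same} and Proposition \ref{future}, $\|z(t)\|_{L^2(J)}\les\rho$ on $[0,T_1]$. Interpolation with the uniform $H^8$ bound gives $\|z(t)\|_{H^2(J)}\les\rho^{3/4}$.

Let $\vartheta$ be a smooth cutoff, equal to zero to the left of $J$ and to one to its right. Then $\vartheta z$ solves the equation of Lemma \ref{carl} with
\[
H=3\vartheta'z_{xx}+3\vartheta''z_x+(\vartheta'''-c\vartheta'+V\vartheta')z .
\]
On the support of $\vartheta$ we have $e^{-\La_0x}\le C\rho^{-1/2}$. Hence
\[
\|e^{-\La_0x}H(t)\|\les\rho^{1/4},\qquad e^{-\tau T_1}\|e^{-\La_0x}\vartheta z(T_1)\|\les\rho^{1/4}.
\]
By \eqref{same} and Proposition \ref{past}, $\|z(0)\|_{L^2(-T,T)}\les\rho$. For $x\ge T$ the weight is at most $\rho^{1/2}$. So $\|e^{-\La_0x}\vartheta z(0)\|\les\rho^{1/2}$.

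Lemma \ref{carl} now gives, for $0\le t\le T_1/6$,
\[
\|e^{-\La_0x}\vartheta z(t)\|\les e^{\tau t}\rho^{1/4}\le\rho^{1/8}=e^{-\La_0L/4}.
\]
We use this for $|x|\le L/8$, and \eqref{frame} for $|x|\ge L/8$. Since $\La_0\ge\ga$, we obtain
\[
\|z(t)\|\les e^{-\ga L/8}=\delta^2 .
\]
For large $T$ it follows that $\|z(t)\|\le\delta$.
\end{proof}

\section{Proof of the main theorems}\label{S6}

We can now state and prove Theorem \ref{main} in detail.

\begin{thm}[Absence of chaos]\label{main2}
Let $f$ satisfy \eqref{hypf}, and let $\cK$ be the hull of a coherent family. Then $\cK$ is compact in every $H^s(\R)$, and $S_t$ is a continuous flow on $\cK$. Moreover:
\begin{enumerate}
\item There are $C,d_0$ such that $\cK$ is covered by $C\rho^{-d_0}$ balls of $L^2$ of radius $\rho$, for every $0<\rho\le1$.
\item Let $N(t,r)$ be the largest cardinality of a subset of $\cK$ whose distinct elements satisfy $\max_{0\le s\le t}\|S_s\phi-S_s\tilde\phi\|>r$. Then, for every $r>0$,
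\[
\lim_{t\to\infty}\frac1t\log N(t,r)=0 .
\]
\end{enumerate}
\end{thm}

\begin{proof}
Everything except (2) was proved in Section \ref{S2}. By the variational principle \cite{Wal}, (2) holds if every ergodic $S_1$-invariant probability measure $\nu$ has entropy $h_\nu=0$. We use Katok's formula \cite{Ka},
\[
h_\nu=\lim_{r\to0}\ \liminf_{n\to\infty}\frac1n\log N_\nu(n,r).
\]
Here $N_\nu(n,r)$ is the least number of balls of radius $r$, for the metric $\max_{0\le j<n}\|S_j\phi-S_j\tilde\phi\|$, whose union has measure at least $1/2$.

Let $\theta,\eta_0,C_0$ be given by Proposition \ref{count}. Take $\ve>0$, a set $G$ as in \eqref{good} with $\nu(G)>1-\ve$, and $0<\eta<\min(\eta_0,\theta/12)$. For large $T$ put $m=\lfloor\theta T/6\rfloor$, so that $\delta\ge e^{-m}$.

\medskip
1. We construct successively finer finite partitions $\mathcal P_j$ of $\{u\in\cN:u(0)\in\cK\}$, such that solutions in the same cell of $\mathcal P_j$ are $\delta$-close in $L^2$ on $[-T,jm]$. The partition $\mathcal P_0$ exists by compactness and \eqref{lip}. Given a cell of $\mathcal P_j$, we split it into two parts, according to whether $S_{jm}u(0)$ belongs to $G$ or not.

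After a time shift by $jm$, the first part is a cluster, if it is not empty. Proposition \ref{count} divides it into at most $e^{C_0\eta T}$ cells with the required property.

For the second part we use Proposition \ref{dim}. At time $jm$ its centers lie in an interval of bounded length. So it can be divided into $C(e^{Cm}/\delta)^{d_0}\le e^{C_1m}$ sets whose diameter at that time is at most $\delta e^{-Cm}$. By \eqref{lip} these sets have the required property. The constant $C_1$ depends only on $\cN$.

\medskip
2. Consider the $\phi\in\cK$ such that $S_{jm}\phi\notin G$ for at most $2\ve n$ indices $j\in\{0,\dots,n-1\}$. By Markov's inequality they form a set of measure at least $1/2$. There are at most $2^n$ choices of these indices, so this set meets at most
\[
\#\mathcal P_0\cdot2^n\exp\big(n(C_0\eta T+2\ve C_1m)\big)
\]
cells of $\mathcal P_n$.

By \eqref{dec}, $\|u(t)-v(t)\|\le\delta$ implies $\|S_tu(0)-S_tv(0)\|\le C\delta$. Therefore
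\[
\liminf_{n\to\infty}\frac1n\log N_\nu(n,C\delta)\le\frac{\log2+C_0\eta T}{m}+2\ve C_1 .
\]

\medskip
3. Let $T\to\infty$. Then $\delta\to0$, and we get $h_\nu\le6C_0\eta/\theta+2\ve C_1$. The constants $C_0,C_1,\theta$ depend on neither $\eta$ nor $\ve$. Hence $h_\nu=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{attr}]
Put
\[
m(t)=\int_{x>3\beta t/4}u^2(t),\qquad m_r(t)=\int\psi(x-y(t)+r)u^2(t).
\]
Apply Lemma \ref{mono} from an arbitrary time $t_1$ onward, with $\ell(t_1)=y(t_1)-r$. This gives
\[
\limsup_{t\to\infty}m(t)\le m_r(t_1)+Ce^{-b_0r}.
\]
On the other hand, the region $x<3\beta t/4$ contributes $o(1)$ to $m_r(t)$, so that $m_r(t)\le m(t)+o(1)$. It follows that $m(t)$ has a limit $m_\infty$, and that $\limsup(m-m_r)\le Ce^{-b_0r}$. This controls the mass in $3\beta t/4<x<y(t)-r$.

The mass in $x>y(t)+r$ is controlled by Lemma \ref{mono} on $[0,t]$ with $\ell(t)=y(t)+r$, because then $\ell(0)\to\infty$ as $t\to\infty$. Altogether,
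\begin{equation}\label{tight}
\limsup_{t\to\infty}\int_{x>3\beta t/4,\ |x-y(t)|>r}u^2(t)\le Ce^{-b_0r}.
\end{equation}

If $m_\infty=0$, the first alternative holds. Otherwise, let $t_n\to\infty$. Along a subsequence, $u(t_n+t,x+y(t_n))$ converges locally uniformly to a global solution $v$, and $y(t_n+t)-y(t_n)$ converges to a function $y_v$. By \eqref{tight}, the set of all such limits is a coherent family, whose members have mass $m_\infty$. Again by \eqref{tight}, $u(t_n)-v(0,\cdot-y(t_n))$ tends to zero in $L^2(x>3\beta t_n/4)$ along the subsequence. This proves the convergence. The last assertion is Theorem \ref{main2}.
\end{proof}

\appendix
\section{Proof of Lemma \ref{carl}}\label{app}

We use the theorem of Calder\'on and Coifman--McIntosh--Meyer \cite{CMM}, in the form for two curves that follows from David \cite{D}: \emph{if $\Gamma_1,\Gamma_2\subset\mathbb C$ are graphs of $1$-Lipschitz functions, then the operators with kernels $\mathbf 1_{|Z-Z'|>\ve}(Z-Z')^{-1}$, $\ve>0$, are bounded from $L^2(\Gamma_2)$ to $L^2(\Gamma_1)$ by an absolute constant.}

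\medskip
\emph{Step 1. Reduction.} Let $\La$ be large, $\la=\La+i\xi$, $p(\la)=c\la-\la^3$ and $g(\xi)=p(\la)-\tau$. Then
\[
\re g=3\La(\xi^2-\xi_0^2),\qquad 3\xi_0^2=\La^2-c+\tau/\La ,
\]
so that $\xi_0>0$ is comparable to $\La$. Put $h=e^{-\La x-\tau t}z$. We solve for the frequencies $|\xi|<\xi_0$ of $h$ forward from $t=0$, and for the others backward from $t=T_1$. This gives $h=h_0-\cT(\mathbf 1_{[0,T_1]}Vh)$, where
\[
\sup_t\|h_0(t)\|\le\|h(0)\|+\|h(T_1)\|+T_1\sup_s\|e^{-\La x}H(s)\| ,
\]
and $\cT$ is the space-time convolution with
\[
\mathsf K(t,x)=\frac1{2\pi}\int\big(\mathbf 1_{t>0,\,|\xi|<\xi_0}-\mathbf 1_{t<0,\,|\xi|>\xi_0}\big)\,\la\,e^{i\xi x+tg(\xi)}\,d\xi .
\]
We claim that
\begin{equation}\label{claim}
\|\chi\cT\chi\|_{L^2_{t,x}\to L^2_{t,x}}\le C/\La .
\end{equation}
Granting this, fix $\La=\La_0$ so large that $CK_1/\La\le1/2$. Then $\|\chi h\|\le2\|\chi h_0\|$ in $L^2([0,T_1]\times\R)$. Moreover,
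\[
|\la|^2\int_0^{T_1}e^{-2s|\re g|}\,ds\le C(1+T_1),
\]
so on this strip $\cT$ maps $L^2_{t,x}$ to $L^\infty_tL^2_x$ with norm at most $C(1+T_1)^{1/2}$. The lemma follows.

It remains to prove \eqref{claim}. Below, constants do not depend on $\La$ or $\tau$.

\medskip
\emph{Step 2. The kernel.} The part $|t|\le\La^{-3}$ of $\mathsf K$ has a space-time symbol bounded by $|\la|\min(\La^{-3},|\re g|^{-1})\le C\La^{-2}$.

For $|t|>\La^{-3}$ let $\Phi=i\xi x+tg(\xi)$, so that $\Phi'=i(x+tp'(\la))$. The frequencies $|\xi|\le\xi_0/2$ contribute $O(\La^2e^{-\La^3|t|/C})$. For $|\xi|\ge\xi_0/2$ we have $|\Phi'|\ge6\La|\xi t|$ and $|\Phi''|=6|\la t|$, and hence
\[
|\partial_\xi(\la/\Phi')|\le\frac{C}{\La^2|t|}.
\]
The integral of $e^{\re\Phi}$ over the range of integration is also at most $C/(\La^2|t|)$. One integration by parts now gives, uniformly in $x$ and with the same formula for both signs of $t$,
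\begin{equation}\label{kernel}
\mathsf K(t,x)=\sum_\pm\pm\frac{\la_\pm}{2\pi i}\,\frac{e^{\pm i\xi_0x+tg(\pm\xi_0)}}{x+tP_\pm}+O(\La^{-4}t^{-2}).
\end{equation}
Here $\la_\pm=\La\pm i\xi_0$ and $P_\pm=p'(\la_\pm)$. Both $|P_\pm|$ and $|\im P_\pm|=6\La\xi_0$ are comparable to $\La^2$. Since $\chi\in L^\infty_tL^2_x$, the remainder in \eqref{kernel} contributes at most $C\int_{\La^{-3}}^\infty\La^{-4}t^{-2}\,dt=C/\La$ to \eqref{claim}.

\medskip
\emph{Step 3. The main terms.} The exponentials in \eqref{kernel} are unimodular characters, so they do not affect operator norms. Let $P=P_\pm$. Expand both factors $\chi$, and write the two space variables as $x=y_i(t)+r$ and $x'=y_j(s)+r'$. Then
\[
\frac1{x-x'+(t-s)P}=\frac1P\,\frac1{Z(t)-\tilde Z(s)},\qquad
Z(t)=t+\frac{y_i(t)+r}P,\quad \tilde Z(s)=s+\frac{y_j(s)+r'}P .
\]
For large $\La$, $Z$ and $\tilde Z$ parametrize graphs of $1$-Lipschitz functions, with speed close to one.

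Also $|Z(t)-\tilde Z(s)|\ge|t-s|\,|\im P|/|P|\ge|t-s|/C$. So the truncation $|t-s|>\La^{-3}$ may be replaced by $|Z-\tilde Z|>\La^{-3}/C$. The error is a kernel of size $O(\La^3)$ supported in $|t-s|\le\La^{-3}$, which is bounded on $L^2$ by Schur's test.

By the theorem quoted above, for fixed $r$ and $r'$ each main term therefore acts on $L^2(dt)$ with norm at most $C|\la_\pm|/|P|\le C/\La$. Integration against $e^{-\ga(|r|+|r'|)/2}$, with the inequalities of Minkowski and Cauchy--Schwarz, gives \eqref{claim}. \qed

\end{document}
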